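\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\title{A short proof that automorphisms of the truth-table degrees are fixed on a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\reals}{2^\omega}
\newcommand{\strings}{2^{<\omega}}
\newcommand{\Dtt}{\ensuremath{D_{tt}}}
\newcommand{\ltt}{\leq_{tt}}
\newcommand{\nltt}{\not\leq_{tt}}
\newcommand{\gtt}{\geq_{tt}}
\newcommand{\ett}{\equiv_{tt}}
\newcommand{\rstrd}{\mathbin{\upharpoonright}}

\begin{document}
\maketitle

\begin{abstract}
Anderson proved that every automorphism $\pi$ of the truth-table degrees is the identity on some cone.  We give a short proof whose only outside ingredient is Lusin's theorem.  We first show that for every Borel function $J$ there is a real $C$ such that for each $X$ some $Y$ satisfies $X \ltt Y \oplus C$ and $J(Y) \ltt X \oplus C$.  We next show that $\pi$ is bounded above by a Borel function, and the theorem follows at once.  Finally, in a separate argument, we lower the base of the cone to $0$, so that the truth-table degrees are rigid.
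\end{abstract}

\section{Introduction}

The automorphisms of a degree structure measure how much of a degree is determined by its position in the ordering.  We are concerned with the truth-table degrees, and first fix our terms.  A real is an element of $\reals$, which we also regard as a subset of $\omega$.

\begin{definition} A truth-table reduction is a Turing functional $\Phi$ which outputs a real on every oracle.  We write $A \ltt B$ if $A = \Phi(B)$ for such a $\Phi$. \end{definition}

By compactness, the use of a truth-table reduction has a computable bound which does not depend on the oracle.  We fix a (noneffective) list $\Phi_0, \Phi_1, \ldots$ of these reductions.  Each is a continuous map from $\reals$ to $\reals$.  We write $\deg X$ for the truth-table degree of $X$ and \Dtt\ for the set of these degrees.

\begin{definition} An automorphism of \Dtt\ is an order isomorphism $\pi$ of $(\Dtt, \ltt)$ onto itself.  It is fixed on the cone with base $b$ if $\pi(x) = x$ whenever $x \gtt b$. \end{definition}

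Automorphisms preserve $\oplus$, since it is the least upper bound.

Anderson \cite{Anderson} proved that every automorphism of \Dtt\ is fixed on a cone.  In this paper we derive his theorem from one measure argument and one finite extension argument.  The complete proof is in Sections \ref{inversion} and \ref{applications}.  It uses no jumps, no Recursion Theorem, and no coding of arithmetic in the degrees.

Anderson also names a base for the cone: $d'' \oplus \pi(d'') \oplus e'' \oplus \pi^{-1}(e'')$, with $d = \pi^{-1}(0''')$ and $e = \pi(0''')$.  We do not keep track of the base during our proof.  Instead we show afterwards, in Section \ref{base}, that if any base works then $0$ does.  In particular we recover Anderson's base.

For comparison, the many-one degrees have automorphisms which are fixed on no cone (Shore, see \cite{Anderson}).  For the Turing degrees, the cone theorem is due to Nerode and Shore \cite{NerodeShore}, and a recent preprint of OpenAI \cite{OpenAI} proves rigidity.  For \Dtt, Kjos-Hanssen showed that automorphisms preserving the jump are fixed above $0^{(4)}$ \cite{KHjump}, and that automorphisms induced by Baire measurable functions are trivial \cite{KHBaire}.  He left open whether \Dtt\ is rigid in ZFC \cite[Question 1.6]{KHBaire}.  Section \ref{base} answers this.

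\section{Background}

The usual plan for a cone theorem goes back to Jockusch and Solovay \cite{JockuschSolovay} and Nerode and Shore \cite{NerodeShore}.  One bounds $\pi(y)$ by some jump of $y$, uses jump inversion to get $\pi(x) \leq x$ for large $x$, and finishes by symmetry.  In \cite{Anderson} both the bound and the inversion take substantial work.  The bound $\pi(y) \ltt y''$ comes from two coding theorems of Mytilinaios and Slaman \cite{MytSla}.  The inversion theorem, which strengthens one of Mohrherr \cite{Mohrherr}, is proved by forcing with $\Pi^0_1$ classes.  It rests on a theorem of Ku\v{c}era and Slaman \cite{KucSla}, requires computable bounds on all indices and oracle questions in the construction, and must then be relativized and iterated.

We keep this plan but replace the jump with an arbitrary Borel function.  The bound becomes easy, because a Borel function may use countably many reals as parameters, and so nothing has to be generated from finitely many degrees.  The inversion also becomes easy, because all the choices made in the construction may be written into the base of the cone, and so nothing has to be done effectively.

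\section{Borel inversion} \label{inversion}

Let $\mu$ be the fair coin measure on $\reals$.  A cylinder of length $l$ is the set of reals extending a given string of length $l$.  It has measure $2^{-l}$.

\begin{theorem}[Lusin, see {\cite[17.12]{Kechris}}] If $J : \reals \to \reals$ is Borel and $r < 1$, then there is a compact set $K$ with $\mu(K) > r$ such that the restriction of $J$ to $K$ is continuous. \label{lusin} \end{theorem}

The idea of the next proof is to shrink $K$ in two alternating ways.  We decide a digit of $J(Y)$ by keeping its more likely value, and we code a digit of $X$ by keeping one of two large pieces of what remains.  Each round costs only a constant factor in measure, so the two pieces can be told apart at a length known in advance.  Coding into a closed set of positive measure is the method of Ku\v{c}era \cite{Kucera} and G\'acs \cite{Gacs}.  Storing an encoder and a decoder in one fixed oracle is familiar from work on Martin's conjecture \cite[Section 4.3]{LutzSiskind}.

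\begin{theorem} Let $J : \reals \to \reals$ be Borel.  Then there is a real $C$ such that for every real $X$ there is a real $Y$ with $X \ltt Y \oplus C$ and $J(Y) \ltt X \oplus C$. \label{invert} \end{theorem}
\begin{proof} We define compact sets $K_\sigma$ for $\sigma \in \strings$, shrinking as $\sigma$ is extended, with $\mu(K_\sigma) \geq 8^{-|\sigma|-1}$.  For the empty string we use a set given by Theorem \ref{lusin} with $r = 1/8$.

Suppose we have $K_\sigma$.  Let $n = |\sigma|$ and $\epsilon = 8^{-n-2}$, so $\mu(K_\sigma) \geq 8\epsilon$.  Choose $v_\sigma \in \{0,1\}$ such that
$$L = \{Y \in K_\sigma \mid J(Y)(n) = v_\sigma\}$$
has measure at least $4\epsilon$.  Since $J$ is continuous on $K_\sigma$, the set $L$ is compact.  The cylinders of length $3n+6$ each have measure $\epsilon$.  Collect them one at a time until their union $U_\sigma$ first satisfies $\mu(L \cap U_\sigma) \geq \epsilon$.  Then $\mu(L \cap U_\sigma) < 2\epsilon$, so the compact sets
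$$K_{\sigma 1} = L \cap U_\sigma \quad \mbox{and} \quad K_{\sigma 0} = L \setminus U_\sigma$$
both have measure at least $\epsilon$, as required.

Let $C$ consist of one block of $1 + 2^{3|\sigma|+6}$ digits for each string $\sigma$, taken in a computable order.  The block records $v_\sigma$ and which cylinders of length $3|\sigma|+6$ make up $U_\sigma$.

Given $X$, use compactness to choose $Y \in \bigcap_n K_{X \rstrd n}$.  For every $n$ we have
$$J(Y)(n) = v_{X \rstrd n} \qquad \mbox{and} \qquad X(n) = 1 \Leftrightarrow Y \in U_{X \rstrd n}.$$
The first formula computes $J(Y)$ from $X \oplus C$.  The second computes $X$ from $Y \oplus C$ by recursion on $n$.  Both procedures only look up entries of finite tables, so they halt on all oracles and are truth-table reductions.
\end{proof}

\section{Applications to automorphisms} \label{applications}

To use Theorem \ref{invert} we need a Borel bound on a given automorphism.  As is standard, we code a real by the members of an independent sequence which lie below some degree.  We build the sequence by finite extensions in the manner of Kleene and Post \cite{KleenePost}, diagonalizing against all subsets at once.  For $G \subseteq \omega$ let $G_n = G \cap \{\langle n, k \rangle \mid k \in \omega\}$ be the part of $G$ in the $n$-th column.

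\begin{theorem} There is a real $G$ such that $G_n \nltt A$ for all $n$ and all $A \subseteq G \setminus G_n$. \label{indep} \end{theorem}
\begin{proof} We devote one stage to each pair $(n,e)$.  Suppose $G \rstrd l$ has been defined.  List the subsets of $\{0, \ldots, l-1\}$ as $A_1, \ldots, A_r$ and pick distinct numbers $k_1, \ldots, k_r \geq l$ in the $n$-th column.  Let $m$ exceed each $k_i$ and the use of each computation $\Phi_e(A_i)(k_i)$.  Set $G(k_i) = 1 - \Phi_e(A_i)(k_i)$ for each $i$, and let $G$ be $0$ elsewhere on $[l,m)$.  This ends the stage.

Any $A \subseteq G \setminus G_n$ is disjoint from $[l,m)$, so it agrees with some $A_i$ below $m$.  Hence $\Phi_e(A)(k_i) = \Phi_e(A_i)(k_i) \neq G_n(k_i)$.
\end{proof}

\begin{theorem} Let $\pi$ be an automorphism of \Dtt.  Then there is a Borel function $J : \reals \to \reals$ such that $\pi(\deg Y) \ltt \deg J(Y)$ for every real $Y$. \label{bound} \end{theorem}
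\begin{proof} Take $G$ from Theorem \ref{indep} and choose reals $P \in \pi^{-1}(\deg G)$ and $H_n \in \pi^{-1}(\deg G_n)$ for $n \in \omega$.  Define
$$J(Y) = \{\langle e, n \rangle \mid H_n \ltt \Phi_e(Y \oplus P)\}.$$
The set of $Y$ with $\langle e, n \rangle \in J(Y)$ is the union over $i$ of the closed sets $\{Y \mid H_n = \Phi_i(\Phi_e(Y \oplus P))\}$, so $J$ is Borel.

Given $Y$, choose $X \in \pi(\deg Y)$ and let $A = \bigcup_{n \in X} G_n$.  Since $A \ltt X \oplus G$, the degree $\pi^{-1}(\deg A)$ lies below $\deg(Y \oplus P)$, and so contains $\Phi_e(Y \oplus P)$ for some $e$.  If $n \in X$ then $G_n$ is the part of $A$ in the $n$-th column, and otherwise $A \subseteq G \setminus G_n$.  Therefore
$$n \in X \ \Leftrightarrow\ G_n \ltt A \ \Leftrightarrow\ H_n \ltt \Phi_e(Y \oplus P) \ \Leftrightarrow\ \langle e, n \rangle \in J(Y).$$
Thus $X \ltt J(Y)$.
\end{proof}

The main theorem follows by putting the bound and the inversion together.

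\begin{theorem}[Anderson \cite{Anderson}] For every automorphism $\pi$ of \Dtt\ there is a degree $b$ such that $\pi(x) = x$ for all $x \gtt b$. \label{main} \end{theorem}
\begin{proof} Take $J$ from Theorem \ref{bound}, take $C$ from Theorem \ref{invert} for this $J$, and let $c = \deg C$.  Let $x \gtt c \oplus \pi(c)$, choose $X \in x$, and let $Y$ be given by Theorem \ref{invert}.  Then
$$\pi(x) \ \ltt\ \pi(\deg Y) \oplus \pi(c) \ \ltt\ \deg J(Y) \oplus \pi(c) \ \ltt\ x \oplus c \oplus \pi(c) \ =\ x.$$
The same argument for $\pi^{-1}$ gives a cone on which $\pi^{-1}(x) \ltt x$, that is, $x \ltt \pi(x)$.  Let $b$ be the join of the two bases.
\end{proof}

\section{The base of the cone} \label{base}

The proof of the cone theorem is now complete.  In this section we use the theorem to lower its own base to $0$.  We need one standard fact about category.

\begin{theorem}[Kuratowski and Ulam, see {\cite[8.41]{Kechris}}] If $M \subseteq \reals \times \reals$ is comeager, then for comeager many $R$ the set $\{Z \mid (R,Z) \in M\}$ is comeager. \label{KU} \end{theorem}

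We also note that
\begin{equation} \mbox{if } T \nltt A \mbox{ then } T \nltt A \oplus Z \mbox{ for comeager many } Z. \label{avoid} \end{equation}
Indeed, each set $\{Z \mid \Phi_e(A \oplus Z) = T\}$ is closed and has no computable member, so it is nowhere dense.

We identify a real $X$ with the 2-adic integer $\sum_n X(n) 2^n$, so that congruence modulo $2^k$ means agreement on the first $k$ digits.  Sums, differences, and products are given by truth-table reductions.  Moreover
\begin{equation} T \ltt (TD) \oplus D \quad \mbox{whenever } D \neq 0. \label{divide} \end{equation}
To see this, write $D = 2^j(1+2E)$ with $j$ fixed, and find $T$ modulo $2^n$ by multiplying $TD/2^j$ by the inverse of $1+2E$ modulo $2^n$.

We outline the argument.  By category, the reductions which correspond under $\pi$ to addition and subtraction work throughout an open set, and by composing them we can iterate a translation.  This idea is from \cite{OpenAI}.  Its 2-adic form, including identity (\ref{step}) below, is taken from Kjos-Hanssen \cite[Lemma 2.5]{KHBaire}, who follows an exposition of \cite{OpenAI} by Marks.  Those arguments need a single function which induces $\pi$ on a comeager set.  Theorem \ref{main} provides only countably many functions, each correct on a set about which we know nothing.  The new point is that this is enough.  The functions have to be correct at just two points of a line with slope $T$, and the pigeonhole principle supplies such points.

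\begin{theorem} Every automorphism $\pi$ of \Dtt\ is fixed on the cone with base $0$. \label{rigid} \end{theorem}
\begin{proof} Let $b$ be given by Theorem \ref{main} and let $B \in b$.  For every real $Y$ we have $\pi(\deg Y) \ltt \pi(\deg Y \oplus b) = \deg Y \oplus b$.  So there is a least $e$ with $\Phi_e(Y \oplus B) \in \pi(\deg Y)$, and we let $f_Y$ be the function $U \mapsto \Phi_e(U \oplus B)$.  Thus $f_Y(Y) \in \pi(\deg Y)$, and there are only countably many functions $f_Y$.

Fix a real $T$ and let $S \in \pi^{-1}(\deg T)$.  It suffices to prove $T \ltt S$.  This gives $\pi(x) \ltt x$ for all $x$, and the same then holds for $\pi^{-1}$.  Suppose $T \nltt S$.

Call a pair $(Y,Z)$ $k$-good if $T \nltt S \oplus Y \oplus Z$ and there are truth-table reductions $\Psi$ and $\Theta$ such that for all $U \equiv Y$ and $V \equiv Z \pmod{2^k}$ we have
\begin{equation} \begin{aligned} f_{Y+Z}(U+V) &= \Psi\big(f_Y(U) \oplus f_Z(V)\big), \\ f_Y(U) &= \Theta\big(f_{Y+Z}(U+V) \oplus f_Z(V)\big). \end{aligned} \label{system} \end{equation}

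\begin{claim} Comeager many pairs are $k$-good for some $k$. \end{claim}
\begin{proof} The first requirement holds for comeager many pairs by (\ref{avoid}).  For every pair we have $Y+Z \ltt Y \oplus Z$ and $Y \ltt (Y+Z) \oplus Z$.  Applying $\pi$, we find $\Psi$ and $\Theta$ for which (\ref{system}) holds at the point $(U,V) = (Y,Z)$.  There are only countably many systems of the form (\ref{system}).  Each has a closed set of solutions $(U,V)$, whose boundary is nowhere dense.  If $(Y,Z)$ lies on none of these boundaries, then its system holds on a neighborhood of $(Y,Z)$.
\end{proof}

The map $(R,Z) \mapsto (R+TZ,Z)$ is a homeomorphism.  So by Theorem \ref{KU} we can fix $R$ such that for comeager many $Z$ the pair $(R+TZ,Z)$ is $k$-good for some $k$.  Sort these $Z$ into countably many classes according to the least such $k$, the string $Z \rstrd k$, and the functions $f_{R+TZ}$ and $f_Z$.  Some class is nonmeager.  Let $k$ be its number, pick $Z$ in it, and let $Y = R+TZ$.  By (\ref{avoid}) the same class contains a $Z_1 \neq Z$ with
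\begin{equation} T \nltt S \oplus Y \oplus Z \oplus Z_1. \label{contra} \end{equation}
Let $D = Z_1 - Z$ and $Y_1 = R + TZ_1 = Y + TD$.  Then $D$ is nonzero and divisible by $2^k$, and we may write $f = f_Y = f_{Y_1}$ and $g = f_Z = f_{Z_1}$.

Let $\Psi$ and $\Theta$ witness that $(Y,Z)$ is $k$-good, and let $U \equiv Y \pmod{2^k}$.  We use the first equation of (\ref{system}) at $(U,Z_1)$ and the second at $(U+D,Z)$.  These two pairs have the same sum, so
\begin{equation} f(U+D) = \Theta\Big(\Psi\big(f(U) \oplus g(Z_1)\big) \oplus g(Z)\Big). \label{step} \end{equation}
By iterating (\ref{step}) we compute $f(Y+mD)$ from $f(Y) \oplus g(Z) \oplus g(Z_1)$, uniformly in $m \in \omega$.

By the definition of $f$, there is a computable $u$ such that $f(U)(n)$ depends only on $U \rstrd u(n)$.  Given $n$, read from $T$ the number $m < 2^{u(n)}$ congruent to $T$ modulo $2^{u(n)}$.  Then $f(Y_1)(n) = f(Y+mD)(n)$.  For each $n$ this procedure composes finitely many total functionals, so it halts on all oracles.  Hence
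$$f(Y_1) \ltt T \oplus f(Y) \oplus g(Z) \oplus g(Z_1).$$
Applying $\pi^{-1}$ gives $Y_1 \ltt S \oplus Y \oplus Z \oplus Z_1$.  Since $TD = Y_1 - Y$ and $D = Z_1 - Z$, it follows from (\ref{divide}) that $T \ltt S \oplus Y \oplus Z \oplus Z_1$.  This contradicts (\ref{contra}).
\end{proof}

\section{Conclusion}

The two halves of the proof of Theorem \ref{main} make different demands on the reducibility.  The coding in Theorem \ref{bound} asks only two oracle questions for each digit, so that theorem also holds for the bounded truth-table degrees.  The reductions in Theorem \ref{invert} ask a growing number of questions.  Our method therefore does not decide whether automorphisms of the bounded truth-table degrees are fixed on a cone.

Since we allow countably many parameters, we also obtain no first order definitions.  In particular, we do not address the question in \cite{Anderson} of defining Turing reducibility inside $(\Dtt, \ltt)$.

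\end{document}
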